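\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\per}{per}\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Spatial random permutations of the lattice and Brownian infinite cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
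\maketitle

\begin{quote}
{\small {\bf Abstract.}
We study random permutations of $\Z^d$, $d\ge3$, in which each jump has a Gaussian weight, or more generally a regular weight with positive Fourier transform. We prove that at high density most points lie in infinite cycles, and that an infinite cycle converges to a nondegenerate Brownian motion under diffusive scaling. The proof rests on an exact identity between cycles and a Markov chain in a random environment.

\vspace{1mm}\noindent
{\it Math.\ Subj.\ Class.:} 60K35, 60F17, 60K37, 82B20, 82B41.}
\end{quote}

\section{Introduction}

Permutations whose jumps are short in space were introduced by Feynman \cite{Fey}, who related the superfluid transition of helium to the appearance of long cycles. When the positions of the points are integrated out, the model can be solved by Fourier transform. S\"ut\H o \cite{Suto} treated the ideal Bose gas in this way. Betz and Ueltschi \cite{BU1,BU2,BU3} allowed general jump weights and cycle weights, and Elboim and Peled \cite{EP} obtained limit laws in all dimensions. In this annealed setting the infinite cycles are random walks \cite{AFY}.

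This article is about the quenched model, in which the points are fixed. It is singled out in \cite{BU2} as the more appealing one for probabilists. The points form a cubic lattice of spacing $\eps$, and a permutation $\pi$ of $\Z^d$ has formal weight $e^{-H(\pi)}$, with
\begin{equation}\label{ham}
H(\pi)=\sum_{x\in\Z^d}\xi\bigl(\eps(\pi(x)-x)\bigr).
\end{equation}
The main example is $\xi(x)=\|x\|_2^2$. The cycles are now self-avoiding and mutually avoiding, and together they fill the lattice. They form a melt of ring polymers. Flory \cite{Flo} argued that self-avoidance is screened in a melt, so that long chains are Brownian, even in dimension three where an isolated self-avoiding walk should not be. The same picture underlies the physics of three-dimensional loop soups \cite{NCSOS}.

Long cycles in the model \eqref{ham} have been observed numerically \cite{GRU,GLU}. Infinite volume measures and the regime of finite cycles are studied in \cite{Betz,AFGL}, and dimension one in \cite{BR,DH}. Reflection positivity gives long-range order and macroscopic cycles for certain other weights \cite{Tag,QT}; the recent article of Klippel, Taggi and Wu \cite{KTW} covers bipartite reflection positive weights of unbounded range. These results do not describe the shape of a cycle. The closest result on that question is due to Elboim and Sly \cite{ES}. They prove that the interchange process has infinite cycles in dimensions $d\ge5$, by a multiscale comparison of the cycle with Brownian motion. Their method uses that two Brownian paths do not meet, which is false in dimension three.

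Our main result is that Flory's prediction holds for \eqref{ham} in every dimension $d\ge3$, at every sufficiently small fixed $\eps$. The origin lies in an infinite cycle with probability close to one, and on this event
\[
\bigl(N^{-1/2}\,\pi^{\lfloor Nt\rfloor}(0)\bigr)_{t\ge0}\ \Longrightarrow\ \text{a nondegenerate Brownian motion.}
\]
See Theorem \ref{main} for the precise statement. As in \cite{BU2}, we assume that $e^{-\xi}$ has positive Fourier transform. We do not reach the critical density. Nor do we prove that the infinite volume state is unique, so the theorem is stated for its ergodic components.

The proof starts from an identity. Mark the sites at a small rate and delete the cycles that carry no mark. Then the orbit of a point, stopped at the same rate, ends with exactly the same law as a Markov chain that runs on the remaining sites and has no self-avoidance. This is an exact form of screening. It comes from a formula for expected determinants, related to the BEST theorem \cite{BEST} and to the formula of Alon and Kozma \cite{AK}. The Markov chain is doubly stochastic, and we homogenize it with ideas of Oelschl\"ager \cite{Oel}, Kozma and T\'oth \cite{KT}, and Bourgeat, Mikeli\'c and Wright \cite{BMW}. Their theorems do not apply directly, because our environment has holes, changes with the scale, and depends on the past of the cycle. The holes are controlled with binary trees of the kind used for random interlacements \cite{Szn,Rath}.

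Section \ref{sec gates} introduces an auxiliary model without spatial structure and proves the identity. Section \ref{sec lattice} defines the lattice model and states the main theorem. In Section \ref{sec geometry} we embed the auxiliary model in the lattice model, and show that infinite cycles exist and are well connected. Section \ref{sec walk} studies the Markov chain and ends with the proof of the main theorem. Two deterministic lemmas are proved in the appendix.

\section{The simple model of random permutations with gates}\label{sec gates}

\subsection{Setting and properties}

Let $V$ be a countable set. A {\it gate system} is a family of pairs $(I_g,O_g)$ of finite sets with $|I_g|=|O_g|$, such that both $(I_g)$ and $(O_g)$ partition $V$. Thus each $x\in V$ is an input of one gate $x^+$ and an output of one gate $x^-$. The random permutation $\sigma$ maps each $I_g$ onto $O_g$ by independent uniform bijections. Conditioning on $\sigma(x)=y$ gives a model of the same kind, in which $(\{x\},\{y\})$ is split off as a separate gate. We call this {\it freezing} the transition.

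Let $z:V\to[0,1]$, and mark each $x$ independently with probability $1-z_x$. A cycle is {\it active} if it is infinite or contains a mark. Let $\cA$ be the union of the active cycles, and let $\mathcal F$ be generated by $\cA$ and by the restriction of $\sigma$ to $V\setminus\cA$. We compare two doubly stochastic matrices on $\cA$,
\begin{equation}\label{defP}
U(x,y)=1_{\sigma(x)=y},\qquad P(x,y)=\frac{1_{y\in O_{x^+}}}{|O_{x^+}\cap\cA|}.
\end{equation}
With $Z={\rm diag}(z)$, put $s_P=\sum_{k\ge0}P(ZP)^k(1-Z)$, and define $s_U$ likewise. Then $s_P(x,\cdot)$ is the law of the endpoint of the chain that starts at $x$ and stops with probability $1-z_y$ each time it steps to a point $y$.

\begin{theorem}\label{thm identity}
Suppose that $z$ has finite support and that $z_x<1$. On the event $x\in\cA$,
\[
\E\bigl[s_U(x,y)\mid\mathcal F\bigr]=s_P(x,y)\qquad\text{for all }y\in\cA.
\]
\end{theorem}

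The proof uses the following relation, where $P_V$ is defined by \eqref{defP} with $\cA=V$.

\begin{lemma}\label{lem det}
If the matrix $W$ has finitely many nonzero entries, then $\E\det(1-WU)=\det(1-WP_V)$.
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, it suffices to show that each minor of $U$ has the corresponding minor of $P_V$ as its expectation. Suppose that two of the rows are inputs of one gate. Exchanging their images preserves the law of $\sigma$ and changes the sign of the minor, so the expectation is zero. The minor of $P_V$ has two equal rows, so it is zero too. In the remaining case the rows are independent, and the claim follows from multilinearity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm identity}]
Fix an atom of $\mathcal F$ of positive probability. Freeze its inactive cycles and remove them, and let $\E'$ refer to the remaining gate model. Given $\sigma$, all remaining cycles are active with probability
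\[
\prod_{\text{finite cycles }\mathsf C}\Bigl(1-\prod_{y\in\mathsf C}z_y\Bigr)=\det(1-ZU).
\]
By Lemma \ref{lem det}, the conditional law on the atom has density $\det(1-ZU)/\det(1-ZP)$. In particular $\det(1-ZP)>0$.

Apply the lemma with $W=Z+tE_{yx}$, where $E_{yx}$ is a matrix unit, and differentiate at $t=0$. If $\det(1-ZU)=0$, there is a cycle on which $z=1$. It does not contain $x$, so its indicator is a null vector of $1-WU$ for every $t$. Such permutations do not contribute, and we obtain
\[
\E'\bigl[\det(1-ZU)\,\bigl(U(1-ZU)^{-1}\bigr)(x,y)\,;\ \det(1-ZU)>0\bigr]=\det(1-ZP)\,\bigl(P(1-ZP)^{-1}\bigr)(x,y).
\]
It remains to multiply by $(1-z_y)/\det(1-ZP)$.
\end{proof}

\begin{corollary}\label{cor identity}
Suppose that $\sup\{z_yz_{y'}:y'\in O_{y^+}\}<1$ and $z_x<1$. Then $\E[1_{x\in\cA}\,s_U(x,y)]=\E[1_{x\in\cA}\,s_P(x,y)]$ for all $y$.
\end{corollary}

\begin{proof}
Apply the theorem to $z1_\Lambda$ and let the finite set $\Lambda$ increase to $V$. In the natural coupling the active sets decrease to $\cA$. The stopping times have uniformly exponential tails, so both laws converge.
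\end{proof}

For a function $u$ on $\cA$ we write
\[
e(x)^2=\tfrac12\sum_yP(x,y)\,|u(x)-u(y)|^2,\qquad \cE(u)=\sum_xe(x)^2 .
\]
For real $u\in\ell^2$ we have $\cE(u)=\langle u,(1-P)u\rangle$. If $u_g$ is the average of $u$ over $O_g\cap\cA$, then
\begin{equation}\label{gate energy}
\cE(u)=\tfrac12\sum_{x\in\cA}\bigl(|u(x)-u_{x^+}|^2+|u(x)-u_{x^-}|^2\bigr)\ \ge\ \tfrac14\sum_{x\in\cA}|u_{x^+}-u_{x^-}|^2 .
\end{equation}

\subsection{A bound on finite cycles}

Let $\Lambda\subset V$ be finite, and let $F\subset\Lambda$ have at most one element. Let $\cL_\Lambda$ consist of the cycles contained in $\Lambda$, together with the orbit of $F$, followed in each direction up to and including its first point outside $\Lambda$. For a function $\phi$ on gates, put
\[
\cW(\phi)=\sum_{x\notin\cL_\Lambda}\bigl(\phi(x^+)-\phi(x^-)\bigr)^2 .
\]
A set $S$ of gates is {\it $\eta$-exposed} if $\sum_{g\in S}\phi(g)\le\eta\sqrt{|S|\,\cW(\phi)}$ for every $\phi\ge0$ that vanishes on the gates with no output in $\Lambda$. This means that $S$ has large capacity in the network that is left when $\cL_\Lambda$ is removed.

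\begin{proposition}\label{prop exposed}
Let $S$ be a set of $m\ge1$ gates, each with at most $\bar n$ inputs, and let $\eta\le\frac14$. Then
\[
\PP\bigl(S\text{ is $\eta$-exposed, and }|I_g\cap\Lambda\cap\cL_\Lambda|\ge n\text{ for all }g\in S\bigr)\le m\,(\bar n/n)^m(4\eta)^{m/2-|F|}.
\]
\end{proposition}

\begin{proof}
Let $Y\subset\Lambda$ consist of one input of each gate of $S$. There are at most $\bar n^m$ such sets, and on the event above at least $n^m$ of them lie in $\cL_\Lambda$. So it suffices to bound the probability of
\[
\Omega_Y=\{S\text{ is $\eta$-exposed},\ Y\subset\cL_\Lambda\}
\]
by $m(4\eta)^{m/2-|F|}$.

Take $z=1_{\Lambda\setminus Y}$ and reveal the inactive cycles. Then perform $\lceil m/2\rceil$ rounds. In each round, freeze all transitions revealed so far, and let $P$ be the chain of the resulting gate system. Let $u(x)$ be the probability that this chain, started at $x$, hits $Y$ before $V\setminus\Lambda$, time zero included. Among the points of $Y$ not yet used, choose $y$ with the smallest $Pu(y)$. Reveal its orbit until it reaches $Y$ or $V\setminus\Lambda$. By Theorem \ref{thm identity}, it reaches $Y$ with conditional probability $Pu(y)$.

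In each round $\cE(u)=\sum_{y'\in Y}(1-Pu(y'))\le m$. For an original gate $g$, let $\phi(g)$ be the average of $u$ over its remaining active outputs, or zero if there are none. Then $Pu(y')=\phi(y'^+)$ for every unused $y'\in Y$. On $\Omega_Y$, both ends of every revealed transition lie in $\cL_\Lambda$. So each $x\notin\cL_\Lambda$ is active and still belongs to its two original gates, and \eqref{gate energy} gives $\cW(\phi)\le4m$. Hence $\sum_{g\in S}\phi(g)\le2\eta m$. At least $m/2$ points are unused, so the chosen one has $Pu(y)\le4\eta$.

On $\Omega_Y$, all rounds but at most $|F|$ end in $Y$. A union bound over the exceptional round finishes the proof.
\end{proof}

\section{The lattice model of random permutations}\label{sec lattice}

From now on $d\ge3$, and $|\cdot|$ is the maximum norm on $\R^d$. We assume that $\xi:\R^d\to\R$ is even and locally Lipschitz, with $\xi(0)=0$, and that for some $c,C>0$,
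\begin{equation}\label{assump}
\xi(x)\ge c|x|-C,\qquad |\nabla\xi(x)|\le C(1+|x|)^C,\qquad \widehat{e^{-\xi}}>0 .
\end{equation}
Examples are $\xi(x)=\|x\|_2^s$ with $1\le s\le2$. Put $p(x,y)=e^{-\xi(\eps(x-y))}$ for $x,y\in\Z^d$.

\subsection{The infinite volume states}

Let $p_K$ be the periodization of $p$ on the torus $(\Z/K\Z)^d$. Let $\PP_K$ be the probability measure on permutations of the torus with weights $\prod_xp_K(x,\pi x)$. Limits $K\to\infty$ are meant locally.

We call a probability measure $\PP$ on permutations of $\Z^d$ a {\it state} if it has the following three properties.
\begin{itemize}
\item[(G)] For finite $A$, and given $\pi$ outside $A$, the bijection $\pi:A\to\pi(A)$ has probability proportional to $\prod_{x\in A}p(x,\pi x)$.
\item[(J)] For distinct $x_1,\dots,x_k$, we have $\PP(\pi x_i=y_i\text{ for all }i)\le\prod_ip(x_i,y_i)$.
\item[(C)] There is a constant $C$ such that, for every finitely supported antisymmetric function $a$ on $\Z^d\times\Z^d$,
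\[
\E\exp\sum_xa(x,\pi x)\le\exp\Bigl(C\sum_{x,y}p(x,y)\bigl(e^{|a(x,y)|}-1\bigr)^2\Bigr).
\]
\end{itemize}

\begin{proposition}\label{prop states}
Let $\eps>0$.
\begin{itemize}
\item[(a)] The measures $\PP_K$ have limit points, and each is a translation invariant state.
\item[(b)] Almost every ergodic component of a translation invariant state, with respect to any group of translations $k\Z^d$, is a state.
\end{itemize}
\end{proposition}

\begin{proof}
For a real $N\times N$ matrix $A$ we have $\per A=\langle\mathbf e,A^{\otimes N}\mathbf e\rangle$, where $\mathbf e$ is the normalized symmetrization of $e_1\otimes\dots\otimes e_N$. Hence the permanent is monotone on positive semidefinite matrices, and it satisfies the Marcus--Newman inequality \cite{MN}
\begin{equation}\label{MN}
\per(AB)^2\le\per(AA^T)\per(B^TB),
\end{equation}
also for rectangular $A,B$. By \eqref{assump} and Fourier inversion, $p\ge\mu>0$ as an operator on $\ell^2(\Z^d)$. The same then holds for $p_K$. We drop the index $K$ for the moment.

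Let $p^{X,Y}$ be the matrix $p$ without the rows in $X$ and the columns in $Y$. Since $p(x,x)\ge1$, we have $\per p^{X,X}\le\per p$. By \eqref{MN} and the factorization $p=p^{1/2}p^{1/2}$, it follows that $\per p^{X,Y}\le\per p$. This is (J) on the torus.

For (C), let $B(x,y)=p(x,y)(e^{a(x,y)}-1)$ and $t_x=\sum_yp(x,y)(e^{|a(x,y)|}-1)^2$. Applying \eqref{MN} to $p^{1/2}$ and $p^{-1/2}(p+B)$ gives
\[
\per(p+B)^2\le\per(p)\,\per\bigl(p+B+B^T+B^Tp^{-1}B\bigr).
\]
By antisymmetry, $B+B^T$ has nonnegative entries and row sums at most $t_x$. So $B+B^T\le{\rm diag}(t)$. The Cauchy--Schwarz inequality gives $B^TB\le{\rm diag}(pt)$. With $D_x=t_x+\mu^{-1}(pt)_x$, the last permanent is therefore at most $\per(p+{\rm diag}\,D)\le\prod_x(1+D_x)\per p$. This is (C), uniformly in $K$.

By (J), the variables $\pi x$ and $\pi^{-1}x$ are tight, so limit points exist. Property (G) prescribes ratios of probabilities of cylinder events. All three properties pass to the limit, which proves (a).

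For (b), let $\mathcal I$ be the invariant $\sigma$-field. Its events agree almost surely with tail events, so (G) holds in the components. Each inequality in (J) and (C) has the form $\E f\le\kappa$, with $f\ge0$ bounded and local. Moreover, the same properties bound the expected product of $m$ distant translates of $f$ by $\kappa^m$. The ergodic theorem gives $\E[\E(f|\mathcal I)^m]\le\kappa^m$ for all $m$, so $\E(f|\mathcal I)\le\kappa$ almost surely. Countably many $f$ suffice.
\end{proof}

\subsection{The infinite cycles}

Let $X_n=\pi^n(0)$ for $n\in\Z$, interpolated linearly to real times. Let $\Omega_\infty$ be the event that the cycle of the origin is infinite.

\begin{theorem}\label{main}
Let $d\ge3$ and assume \eqref{assump}. There is $\eps_0>0$ such that the following holds for every $\eps<\eps_0$ and every translation invariant ergodic state $\overline\PP$.
\begin{itemize}
\item[(a)] We have $\overline\PP(\Omega_\infty)>0$, and $\overline\PP(\Omega_\infty)\to1$ as $\eps\to0$, uniformly in the state.
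\item[(b)] For every $q\ge1$, we have $\sup_{n\ge1}n^{-q/2}\,\overline\E\bigl[|X_n|^q\mid\Omega_\infty\bigr]<\infty$.
\item[(c)] There is a deterministic positive definite matrix $\Sigma$ such that, under $\overline\PP(\,\cdot\mid\Omega_\infty)$, the process $(N^{-1/2}X_{Nt})_{t\ge0}$ converges in law in $C([0,\infty),\R^d)$ to Brownian motion with covariance $\Sigma$.
\end{itemize}
\end{theorem}

By Proposition \ref{prop states}, the theorem applies to almost every ergodic component of every limit point of $(\PP_K)$. The spacing $\eps$ stays fixed as $N\to\infty$.

Recentering $\pi$ at $\pi(0)$ preserves $\overline\PP$. Indeed, if $\pi_y$ denotes $\pi$ seen from $y$, then $\sum_y\overline\E[1_{\pi0=y}f(\pi_y)]=\sum_y\overline\E[1_{\pi(-y)=0}f(\pi)]=\overline\E f$. So $X$ has stationary increments, also when conditioned on $\Omega_\infty$.

\section{Gates for the lattice model and geometry of the infinite cycles}\label{sec geometry}

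We use the parameters
\[
\ell=\lceil\eps^{-9/10}\rceil,\quad M=\lceil\eps^{-1/8}\rceil,\quad H=\ell M,\quad n=\ell^d/M,\quad k_0=\lceil\log^2\eps\rceil,\quad J=k_0/\eps,\quad \delta=\eps^{1/20}.
\]
For small $\eps$ we have $3\ell\le J$ and $k_0J\le H$.

Let $\PP$ be an ergodic component of $\overline\PP$ with respect to $2\ell\Z^d$. It is a state, and $\overline\PP$ is the average of its translates by the points of $Q=\{0,\dots,2\ell-1\}^d$. We work with $\PP$.

\subsection{Construction of the gates}

We index {\it hubs} by $v\in\Z^d$ and place the hub $v$ at $\ell v$. It is even or odd according to the parity of $\sum_iv_i$. For even $v$ let
\[
B_v=\ell v+\{0,\dots,2\ell-1\}\times\{0,\dots,\ell-1\}^{d-1}.
\]
These blocks partition $\Z^d$. For odd $w$ let
\[
q_w(y)=\frac{1-\delta}{2d}\,p(\ell w,y)\,1_{|y-\ell w|\le2J}.
\]
If $x\in B_v$, $w\sim v$ and $|y-\ell w|\le2J$, then \eqref{assump} gives $|\log p(x,y)-\log p(\ell w,y)|\le C\eps\ell k_0^C\le\delta/2$. Hence
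\begin{equation}\label{labels}
\sum_{w\sim v}q_w(y)\le p(x,y),\qquad\text{and}\qquad q_w(y)\ge\frac{1-2\delta}{2d}\,p(x,y)\ \text{ if }|x-y|\le J.
\end{equation}

Given $\pi$, each site $x\in B_v$ independently receives the label $w\sim v$ with probability $q_w(\pi x)/p(x,\pi x)$. With the remaining probability it is unlabelled. Let $n_{vw}$ be the number of sites of $B_v$ with label $w$. Number these sites uniformly at random, and give the $i$-th one the {\it wire} $(v,w,i)$, located at $\ell v$. Let $V$ consist of all sites and wires. The permutation $\sigma$ of $V$ sends an unlabelled site $x$ to $\pi x$. It sends a labelled site $x$ to its wire, and this wire to $\pi x$.

We define a gate system $\cG$ on $V$, with three kinds of gates.
\begin{itemize}
\item An even hub $v$ has the labelled sites of $B_v$ as inputs, and their wires as outputs.
\item An odd hub $w$ has the wires $(\cdot,w,\cdot)$ as inputs, and their images as outputs.
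\item An unlabelled site $x$ gives the gate $(\{x\},\{\pi x\})$.
\end{itemize}
A hub has at most $\bar n=4d\ell^d$ inputs, and its inputs and outputs lie within distance $2J$ of it.

\begin{lemma}
Given $\cG$, the permutation $\sigma$ follows the gate model of Section \ref{sec gates}.
\end{lemma}

\begin{proof}
Condition on the images, labels and numbers of all sites outside a finite union of blocks. By (G), the remaining data have probability proportional to
\[
\prod_{x\text{ with a label }w}q_w(\pi x)\prod_{x\in B_v\text{ unlabelled}}\Bigl(p(x,\pi x)-\sum_{w\sim v}q_w(\pi x)\Bigr)\prod_{v,w}\frac1{n_{vw}!}.
\]
This is a function of $\cG$. So any finite family of the bijections is uniform, given $\cG$ and the other bijections.
\end{proof}

\subsection{Bad cells}

For $c\in\Z^d$, the {\it cell} $c$ is the cube $\Delta_c=Hc+[-3H,3H]^d$. Its central hub is $Mc$. We call $c$ {\it defective} if one of the following occurs.
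\begin{itemize}
\item[(D1)] For some $x$ with $|\pi x-x|>J$, the segment $[x,\pi x]$ meets $Hc+[-4H,4H]^d$.
\item[(D2)] Some $x\in\Delta_c$ starts an orbit segment of $k_0$ distinct unlabelled sites.
\item[(D3)] Two adjacent hubs in $\Delta_c$ have $n_{vw}<3n$.
\end{itemize}

\begin{lemma}\label{lem defects}
All cells of a finite set $S$ are defective with probability at most $\eta_1^{|S|}$, where $\eta_1\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
By passing to a subset of size at least $9^{-d}|S|$, we may assume that the cubes in (D1) are disjoint. A segment $[x,y]$ with $|x-y|>J$ meets a number $N(x,y)\le C|x-y|/J$ of them. For small $\eps$ this gives $p(x,y)\eps^{-N(x,y)}\le Ce^{-c\eps|x-y|/2}$. We use Markov's inequality for the product of $\eps^{-N(x,\pi x)}$ over the long jumps, expand the product, and apply (J). The probability that (D1) holds on all of $S$ is then at most
\[
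\eps^{|S|}\exp\Bigl(C|S|\sum_{|y|>J}(H+|y|)^de^{-c\eps|y|/2}\Bigr)\le(e\eps)^{|S|}.
\]
Given $\pi$, consider the cells where (D1) fails. By \eqref{labels}, each satisfies (D2) or (D3) with probability at most $CH^d(2\delta)^{k_0}+CM^de^{-c\ell^d}\le\eps$. These events depend on disjoint sets of labels. Summing over the subset where (D1) holds gives the bound $((e+1)\eps)^{|S|}$.
\end{proof}

Let $F$ be empty or consist of one site $x_0\in Q$. Let $\cL$ be the union of the finite cycles of $\sigma$ and of the cycle through $F$. A hub is {\it depleted} if at least $n$ of its inputs lie in $\cL$. A cell $c$ is {\it bad} if it is defective or if $\Delta_c$ contains a depleted hub.

Let $b$ be the large integer, depending only on $d$, that is fixed in the appendix. A point of $\Z^d$ is $0$-bad if it is a bad cell. For $j\ge1$, a point $x\in b^j\Z^d$ is {\it $j$-bad} if the cube
\begin{equation}\label{defQ}
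\cQ(x)=\{y\in b^{j-1}\Z^d:|y-x|\le2b^j\}
\end{equation}
contains two $(j-1)$-bad points at distance more than $12b^{j-1}$. Otherwise $x$ is {\it $j$-good}.

\begin{proposition}\label{prop bad}
For small $\eps$ we have $\PP(x\text{ is $j$-bad})\le C_\eps^{|F|}\eta_0^{2^j}$, where $\eta_0\to0$ as $\eps\to0$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the set of sites and wires in a large box. In this proof, depleted refers to $\Lambda\cap\cL_\Lambda$ in place of $\cL$, and we declare good every cell whose center is farther than $10H$ from $\Lambda$. It suffices to prove the bound in this setting, because $\Lambda\cap\cL_\Lambda$ increases to $\cL$.

The bad set is now finite. If $x$ is $j$-bad, Lemma \ref{lem tree} provides $i\ge j$ and a set $S$ of $2^i$ bad cells, from a deterministic list of at most $C^{2^i}$ sets. The cubes $\Delta_c$, $c\in S$, are disjoint. Each $c\in S$ has a good neighbour $c'$, and \eqref{tree bound} holds. By Lemma \ref{lem defects}, at least half of a given $S$ is defective with probability at most $(4\eta_1)^{2^{i-1}}$.

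Suppose instead that the set $S'$ of nondefective cells of $S$ has size $m\ge2^{i-1}$. For $c\in S'$, the cube $\Delta_c$ contains a depleted hub. It is therefore close to $\Lambda$, and the hub $Mc'$ is not depleted. Walk from $Mc'$ towards a depleted hub of $\Delta_c$ along a shortest lattice path, and let $s(c)$ be the first depleted hub on the way. A hub that is not depleted has fewer than $n+3$ inputs in $\cL_\Lambda$, and fewer than $n+3$ outputs in $\cL_\Lambda$. So each edge traversed carries at least $n$ wires outside $\cL_\Lambda$. The same holds on the segment between the central hubs of two adjacent good cells, unless one of them was declared good.

Let $\phi$ be as in the definition of exposed sets, and put $\varphi(c)=\phi(Mc)$. Then $\varphi$ vanishes on the cells declared good and on their neighbours. With $\cD$ as in the appendix, the Cauchy--Schwarz inequality along the paths above gives
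\[
\cD(\varphi)+\sum_{c\in S'}\bigl(\phi(s(c))-\varphi(c')\bigr)^2\le C\,\frac Mn\,\cW(\phi).
\]
By \eqref{tree bound}, the set $s(S')$ is $\eta$-exposed, with $\eta=C(M/n)^{1/2}$ and $C$ depending only on $d$. Given $S$ and $m$, there are at most $4^m(7M)^{dm}$ possible sets $s(S')$. We apply Proposition \ref{prop exposed} conditionally on $\cG$. The probability of this second case is at most
\[
\sum_{m\ge2^{i-1}}4^m(7M)^{dm}\,m\,(4dM)^m(4\eta)^{m/2-|F|}.
\]
Since $M^{d+1}\eta^{1/2}\le C\eps^{(8d-15)/80}\to0$, the claim follows by summing over $S$ and $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (a)]
Take $F=\emptyset$ and $j=0$. Each hub is depleted with probability at most $\eta_0$. Each site is unlabelled with probability at most $2\delta+\sum_{|y|>J}p(0,y)$. So the expected fraction of the sites of a block that lie in finite cycles is at most the sum of these two bounds and $1/M$. This tends to zero.
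\end{proof}

\subsection{Connectivity}

We now fix a small $\eps$, and constants may depend on it and on the state. Let $\overline V$ consist of the sites and of all possible wires $(v,w,i)$, $i\le2\ell^d$. For $x\in\overline V$, let $[x]$ be the point $v\in\Z^d$ such that $x$ is located in $2\ell v+Q$. From here on $v$ is such a coarse position. We write $o_v$ for the site $2\ell v$, and $B(v,\rho)=\{x\in\overline V:|[x]-v|\le\rho\}$. Let $\chi$ be the indicator of the sites.

For $h\in[0,1]$ take $z=(1+h\chi)^{-1}$, and couple the marks for all $h$ by independent uniform variables. Let $\cA_h$ be the active set. As $h\downarrow0$ it decreases to $\cA_0$, the union of the infinite cycles. We keep the symbol $\PP$ for the joint law of $\pi$ and all auxiliary variables. It is a factor of the product of an ergodic system and an i.i.d.\ field. So it is ergodic under the shifts $\tau_v$, which recenter the configuration at $o_v$.

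We will condition on the past of a site $x_0\in Q$. Write $L=h^{-1/2}$, and let $0\le N'\le C_0L^2$ be an integer, with $C_0$ arbitrary but fixed. If $x_0\in\cA_0$, let $\Gamma$ be the part of its $\sigma$-orbit from $\pi^{-N'}x_0$ up to, but excluding, $x_0$. Otherwise let $\Gamma=\emptyset$. Freeze the transitions that start in $\Gamma$, and let $P$ be the chain \eqref{defP} on $\cA_h$ for the resulting gates. Two active points are {\it adjacent} if they belong to a common gate, as inputs or outputs. Let $\cM\supset\cA_0$ be the union of the infinite components of this graph. We write $P_0$ for the chain with $h=0$ and $\Gamma=\emptyset$.

A random field $\Psi_v\ge1$ is {\it tame} if, for every $q$, the moment $\E\Psi_v^q$ is bounded uniformly in $v$, $h$ and $N'$. Sums and products of tame fields are tame, and so are their maxima over balls of tame radius. By (J), the longest jump from or to $B(v,0)$ is bounded by a tame field.

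\begin{proposition}\label{prop connect}
There is a tame field $R$ such that, for all $v$ and all $\rho\ge R_v$:
\begin{itemize}
\item[(a)] $B(v,C\rho)$ contains a point of $\cA_0\setminus\Gamma$.
\item[(b)] Any two points of $B(v,\rho)\cap\cM\setminus\Gamma$ are joined by a path in $B(v,C\rho)$.
\item[(c)] Every finite component that meets $B(v,\rho)$ lies in $B(v,C\rho)$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $F=\{x_0\}$, and let $y_j$ be a point of $b^j\Z^d$ nearest to $o_v/H$. By Proposition \ref{prop bad}, there is a tame $R$ such that $y_j$ is $j$-good whenever $b^j\ge R_v$. Take the least $j$ with $b^j\ge\rho$, and let $\cK=\cK(y_j)$ be the connected set of good cells from Lemma \ref{lem crossing}. Adjacent hubs in a good cell share a wire outside $\cL$. Such a wire lies in $\cA_0\setminus\Gamma$, and it stays in both hubs after the freezing. This proves (a). It also shows that the hubs in the cells of $\cK$ are connected to each other within $B(v,C\rho)$, and to an infinite cycle.

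Consider a self-avoiding path of active points outside $\Gamma$, from $B(v,\rho)$ to distance at least $2Hb^j$ from $Hy_j$. Draw it as a polygonal curve. By Lemma \ref{lem crossing}, for some $c\in\cK$ it crosses the annulus between distances $H$ and $2H$ from $Hc$. Suppose that no step of this crossing goes through a hub. Then the crossing is an orbit segment of unlabelled sites, run forwards or backwards. Since (D1) fails, it has at least $H/J\ge k_0$ steps, so (D2) holds, a contradiction. The path therefore goes through a hub of $\Delta_c$. This proves (c).

For (b), it remains to find such a path from each $x\in B(v,\rho)\cap\cM\setminus\Gamma$. Follow any infinite path from $x$. If it is about to enter $\Gamma$, then it is at $x_0$, or in the gate that has the first point of $\Gamma$ as an output. Continue instead along the forward orbit of $x_0$, or along the backward orbit that precedes $\Gamma$. Then erase loops.
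\end{proof}

\section{The random walk model of the infinite cycles}\label{sec walk}

Let $T$ be independent of everything else, with $\PP(T\ge k)=(1+h)^{-k}$. For bounded $f$ on $\R^d$, put $f_L(x)=f([x]/L)$. Let $u$ be the bounded solution on $\cA_h$ of
\begin{equation}\label{eq u}
(1-P)u=h\chi\,(f_L-u).
\end{equation}
Thus $u(x)=\sum_yw(x,y)f_L(y)$, where $w(x,\cdot)$ is the law of the endpoint of the chain when stopping is also allowed at time zero.

Let $Y$ be a function of $(\pi^{-k}x_0)_{0\le k\le N'}$ with $|Y|\le1$. Apply Corollary \ref{cor identity} conditionally on $\cG$ and on the $\sigma$-orbit from $\pi^{-N'}x_0$ to $x_0$. Since $\PP(x_0\in\cA_h\setminus\cA_0)\to0$, we get
\begin{equation}\label{key}
\E\bigl[Y1_{x_0\in\cA_0}\,f_L(\pi^Tx_0)\bigr]=\E\bigl[Y1_{x_0\in\cA_0}\,u(x_0)\bigr]+o(1)\,\|f\|_\infty\qquad(h\to0).
\end{equation}
The same holds with $1_\Gamma$ in place of $f_L$. Our aim is to show that $u(x_0)$ has a deterministic limit.

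From now on, $\cE$ and all sums over $x$ refer to $\cM$, unless indicated otherwise. The chain observed at sites is doubly stochastic, and it steps from a wire to a site. So $u\in\ell^1$ when $f$ has compact support, and for real $f$,
\begin{equation}\label{energy}
\cE(u)+h\sum_x\chi u^2=h\sum_x\chi f_Lu\le CL^{d-2}.
\end{equation}

\subsection{Extension and divergence form}

For $x\in\cM\setminus\Gamma$ let $x^*=x$. For any other $x\in\overline V$, let $x^*$ be the point of $\cM\setminus\Gamma$ that minimizes $|[x^*]-[x]|$, with ties broken by a translation invariant order. For any function $u$ on $\cM$ we put $\tilde u(x)=u(x^*)$.

\begin{lemma}\label{lem ext}
Let $\Psi$ be tame, and let $\osc_v$ and $\sup_v$ be taken over $B(v,\Psi_v)$. There is a tame $\Psi'$ such that, for every $u$,
\begin{equation}\label{osc}
\osc_v\tilde u\le C\sum_{x\in B(v,\Psi'_v)}e(x),\qquad {\sup}_v|\tilde u|\le\sum_{x\in B(v,\Psi'_v)}|u(x)|.
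\end{equation}
For $1\le r<2$ and $\rho\ge1$ there is a random variable $\Xi$, with moments bounded uniformly in $\rho,h,N'$, such that for every $u$,
\begin{equation}\label{Lr}
\Bigl(\rho^{-d}\sum_{|v|\le\rho}(\osc_v\tilde u)^r\Bigr)^{1/r}\le\Xi\,\bigl(\rho^{-d}\cE(u)\bigr)^{1/2}.
\end{equation}
The same holds with $\sup_v|\tilde u|$ on the left and $\sum_x|u(x)|^2$ in place of $\cE(u)$.
\end{lemma}

\begin{proof}
The values of $u$ on a gate differ by at most $C$ times the sum of $e(x)$ over its active inputs. So \eqref{osc} follows from Proposition \ref{prop connect} (a) and (b). Consequently $\sum_{|v|\le\rho}(\osc_v\tilde u)^r\le\sum_x\Theta(x)e(x)^r$, where
\[
\Theta(x)=C\sum_{|v|\le\rho}(\Psi'_v)^d\,1_{|[x]-v|\le\Psi'_v}.
\]
Tameness gives $\|\Theta(x)\|_q\le C_q\sum_{|v|\le\rho}(1+|[x]-v|)^{-3d}$ for every $q$. Now \eqref{Lr} is H\"older's inequality with exponents $2/r$ and $2/(2-r)$. The last claim is proved in the same way.
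\end{proof}

The chain is not reversible, and we must control its drift. This is the role of (C). Put
\[
\cB(\phi,u)=\sum_{x\in\cM}\phi(x)\,(1-P)u(x).
\]

\begin{lemma}\label{lem div}
There are bilinear forms $\beta_v$ and a tame field $\Psi$ such that
\[
\cB(\phi,u)=\sum_v\beta_v(\phi,u),\qquad|\beta_v(\phi,u)|\le\Psi_v\,\osc_v\phi\,\osc_vu,
\]
for all functions $\phi,u$ on $\overline V$ with $\phi$ finitely supported. The forms $\beta_v^0$ for $P_0$ are stationary, and so is their field $\Psi$. Moreover $|(\beta_v-\beta^0_v)(\phi,u)|\le\theta_v\osc_v\phi\,\osc_vu$, where $L^{-d}\sum_{|v|\le KL}\E\theta_v^q\to0$ as $h\to0$, for all $K$ and $q$.
\end{lemma}

\begin{proof}
We first construct a stream function. For $v,v'\in\Z^d$ consider the lattice path from $v$ to $v'$ that changes the coordinates in order. Let $\vartheta_{v,v'}$ be half its unit flow, minus half the unit flow of the corresponding path from $v'$ to $v$. For a finitely supported $1$-form $\alpha$ on $\Z^d$, let
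\[
\cJ(\alpha)=\sum_{x\in\Z^d}\langle\vartheta_{[x],[\pi x]},\alpha\rangle,
\]
and let $\cJ_h(\alpha)$ be the same sum over the sites of $\cA_h$.

The function $a(x,y)=\langle\vartheta_{[x],[y]},\alpha\rangle$ is antisymmetric. Its square is at most $d|x-y|$ times the sum of $\alpha^2$ over the box spanned by $[x]$ and $[y]$. Since $p$ decays exponentially, $\sum p\,(e^{|a|}-1)^2\le C$ when $\|\alpha\|_2$ is small enough. Truncating $a$ and using (C) and Fatou's lemma, we get $\E e^{\pm\cJ(\alpha)}\le C$ for such $\alpha$. Thus $\|\cJ(\alpha)\|_q\le C_q\|\alpha\|_2$ for all $\alpha$ and $q$.

Let $\pi'$ be obtained from $\pi$ by reversing all inactive cycles. By (G) and the symmetry of $p$, reversing those inside a finite box preserves the law. Hence $\pi'$ has the law of $\pi$. Since $\cJ_h$ is the average of $\cJ$ at $\pi$ and at $\pi'$, it obeys the same bounds. So $\cJ_h$ extends to $\ell^2$, and $\cJ_h(\alpha)\to\cJ_0(\alpha)$ in every $L^q$. Also $\cJ_h$ vanishes on gradients of finitely supported functions, and hence on their $\ell^2$ closure.

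Let $\rm d$ be the lattice exterior derivative and $G$ the lattice Green function. As $d\ge3$, the gradient of $G$ is square summable. So for each plaquette $\square$ we can define $\psi_h(\square)=\cJ_h({\rm d}^*G\delta_\square)$. This field is stationary, its moments are bounded uniformly in $h$, and $\psi_h\to\psi_0$ in every $L^q$. The decomposition $\alpha={\rm d}^*G{\rm d}\alpha+{\rm d}G{\rm d}^*\alpha$ gives
\begin{equation}\label{stream}
\cJ_h(\alpha)=\sum_\square\psi_h(\square)\,{\rm d}\alpha(\square).
\end{equation}
By linearity, this holds almost surely for all finitely supported $\alpha$ at once.

Call a bilinear expression in $(\phi,u)$ {\it local} if it has tame range and tame coefficients, and is unchanged when constants are added to $\phi$ or $u$. We decompose $\cB$ into local terms.

By double stochasticity and Proposition \ref{prop connect} (c), the sum of $\phi\,(1-P)u$ over a finite component is local. So we may replace $\cM$ by $\cA_h$. The sum of $\phi\,(U-P)u$ over the active inputs of a gate is local. So we may replace $P$ by $U$. Next, put $\gamma(x,y)=\frac12(\phi(x)+\phi(y))(u(x)-u(y))$. Then
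\[
\phi(x)\bigl(u(x)-u(\sigma x)\bigr)=\gamma(x,\sigma x)+\tfrac12\bigl(\phi(x)-\phi(\sigma x)\bigr)\bigl(u(x)-u(\sigma x)\bigr),
\]
and the last term is local. It remains to treat $\sum_{x\in\cA_h}\gamma(x,\sigma x)$.

The sum of $\gamma$ around a closed circuit of tame size is local. Let $\alpha(v,v')=\gamma(o_v,o_{v'})$ for $v\sim v'$. For each active site $x$, go from $o_{[x]}$ to $x$, follow $\sigma$ to $\pi x$, go to $o_{[\pi x]}$, and return against the flow $\vartheta_{[x],[\pi x]}$. This is an average of two circuits. When we sum over $x$, the steps between $x$ and $o_{[x]}$ cancel. So $\sum\gamma(x,\sigma x)$ equals $\cJ_h(\alpha)$ plus local terms. Each term of \eqref{stream} is local too.

Assign each term to a position $v$ by a translation covariant rule. This defines $\beta_v$. The plaquette terms converge because $\psi_h\to\psi_0$. The other terms agree with those of $\beta_v^0$ unless $B(v,\Psi_v)$ meets $\Gamma$ or $\cA_h\setminus\cA_0$. Since $|\Gamma|\le CL^2=o(L^d)$, the last claim follows.
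\end{proof}

Below, $\osc_v$ refers to the field $\Psi$ of this lemma. We will twice use the following elementary identity, valid for real $u$ and finitely supported $W$:
\begin{equation}\label{cacc}
\cB(Wu,u)=\sum_xW(x)e(x)^2+\tfrac12\cB(W,u^2).
\end{equation}

\subsection{Moments}

\begin{proof}[Proof of Theorem \ref{main} (b)]
Take $\Gamma=\emptyset$ and $f=1_{[-1,1]^d}$, so that $0\le u\le1$. Let $K\ge2$ and $s\ge1$. Let $t(v)$ be the distance from $|v|/L$ to the complement of $[K,5K]$, and put $W(x)=t([x])^s$. Since $Wf_L=0$, equations \eqref{eq u} and \eqref{cacc} and Lemma \ref{lem div} give
\begin{equation}\label{agmon}
\sum_xW\,(e^2+h\chi u^2)\le\sum_v\Psi_v\,\osc_vW\ {\sup}_v\tilde u\ \osc_v\tilde u.
\end{equation}
On a wire, $u$ is an average of values at nearby sites. So after enlarging $\Psi'\ge\Psi$ we may keep only sites in the second bound of \eqref{osc}.

Call $v$ regular if $t(v)\ge t_0$ and $\Psi'_v\le t(v)^\kappa$. For such $v$, the function $t$ varies by at most a factor $2$ on $B(v,\Psi'_v)$, and $\osc_vW\le C\Psi'_v\,t(v)^{s-1}/L$. As $h=L^{-2}$, the term of $v$ in \eqref{agmon} is at most
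\[
C\,(\Psi'_v)^{d+2}\,t(v)^{-1}\sum_{x\in B(v,\Psi'_v)}W\,(e^2+h\chi u^2).
\]
Each $x$ occurs for at most $Ct([x])^{d\kappa}$ regular $v$. If $\kappa$ is small and $t_0$ is large, the regular terms add up to at most half of the left side of \eqref{agmon}.

For the other $v$, the value $t(v)$ is bounded by a tame field. Their terms are at most $L^{-1}\Psi''_v\osc_v\tilde u$ with $\Psi''$ tame, and they vanish unless $|v|\le5KL+\Psi_v$. By \eqref{Lr} and \eqref{energy}, their sum has expectation at most $CK^{d/2}L^{d-2}$. Therefore
\[
\E\sum_{2KL\le|[x]|\le4KL}\chi u^2\le C_sK^{d/2-s}L^d .
\]
We apply the Cauchy--Schwarz inequality and sum over dyadic $K$. Since $s$ is arbitrary, $\E\sum_x\chi u\,(1+|[x]|/L)^q\le C_qL^d$ for every $q$. Now $u(x)=\sum_{|[y]|\le L}w(x,y)$, so stationarity gives
\[
\sum_{x\in Q}\E\Bigl[1_{x\in\cM}\sum_yw(x,y)\,|[y]|^q\Bigr]\le C_qL^q.
\]
By Proposition \ref{prop connect} (c) we may replace $\cM$ by $\cA_h$. Corollary \ref{cor identity} then yields $\overline\E[1_{\Omega_\infty}|X_T|^q]\le C_qh^{-q/2}$.

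Let $m_k=\|1_{\Omega_\infty}X_k\|_q$. Stationarity of the increments gives $m_k\le m_i+m_{k-i}$. Averaging over $i$ and taking $h=1/k$, we find $m_k\le\frac2{k+1}\sum_{i\le k}m_i\le C\,\E m_T\le C\sqrt k$.
\end{proof}

\subsection{Homogenization}

In the next definition and lemma, $h=0$ and $\Gamma=\emptyset$. We write $x+v$ for the translate of $x\in\overline V$ by $2\ell v$. A {\it harmonic cocycle} is a real random function $D$ on $\overline V$ such that $D(x)\in L^r(\PP)$ for all $x$ and all $r<2$, and
\[
D(\omega,x+v)-D(\omega,o_v)=D(\tau_v\omega,x),\qquad D(x)=D(x^*),\qquad (1-P_0)D=0\ \text{ on }\cA_0 .
\]
Its slope $a\in\R^d$, flux $\mathsf j\in\R^d$ and energy $\mathsf e\in[0,\infty]$ are
\[
a_i=\E D(o_{e_i}),\qquad\mathsf j_i=\E\beta^0_0([\cdot]_i,D),\qquad\mathsf e=\E\sum_{[x]=0}e(x)^2,
\]
where $e(x)$ is computed from $D$. By the cocycle relation and H\"older's inequality, $\Psi_0^k\osc_0D\in L^r$ for all $k$ and all $r<2$. So the flux is well defined.

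\begin{lemma}\label{lem cocycle}
Every harmonic cocycle satisfies $\mathsf e=a\cdot\mathsf j$, and $\mathsf e>0$ unless $D=0$. In particular, $D$ is determined by its slope.
\end{lemma}

\begin{proof}
Fix $r\in(\frac{2d}{d+1},2)$. Its conjugate exponent $r'$ is smaller than $r^*=\frac{dr}{d-r}$. By the ergodic theorem, the discrete gradient of $y\mapsto L^{-1}D(o_{\lfloor Ly\rfloor})$ is almost surely bounded in $L^r([-2,2]^d)$ and converges weakly to $a$. By the Rellich--Kondrachov theorem there are constants $c_L$ such that
\[
L^{-1}\bigl(D(o_{\lfloor Ly\rfloor})-c_L\bigr)\to a\cdot y\qquad\text{in }L^{r'}([-2,2]^d).
\]
Let $\Phi\ge0$ be smooth and supported in $[-1,1]^d$, with integral $1$. Apply \eqref{cacc} to $W=\Phi_L$ and $D-c_L$. The left side vanishes, so
\[
\sum_x\Phi_Le^2=-\sum_v\bigl(D(o_v)-c_L\bigr)\beta^0_v(\Phi_L,D)-\tfrac12\sum_v\beta^0_v\bigl(\Phi_L,(D-D(o_v))^2\bigr).
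\]
For large $L$, only $|v|\le2L$ contribute. The last sum is at most
\[
\frac CL\sum_{|v|\le2L}(\Psi_v\osc_vD)^2\le\frac CL\Bigl(\sum_{|v|\le2L}(\Psi_v\osc_vD)^r\Bigr)^{2/r}=O(L^{2d/r-1})=o(L^d).
\]
Taylor's formula gives
\begin{equation}\label{taylor}
\beta^0_v(\Phi_L,D)=L^{-1}\sum_i\partial_i\Phi(v/L)\,\beta^0_v([\cdot]_i,D)+O\bigl(L^{-2}\Psi_v^3\osc_vD\bigr).
\end{equation}
We divide by $L^d$ and use H\"older's inequality and the ergodic theorem. The result is $\mathsf e=-\int(a\cdot y)\,\mathsf j\cdot\nabla\Phi\,dy=a\cdot\mathsf j$.

If $\mathsf e=0$, then $D$ is constant on $\cA_0$, which is connected by Proposition \ref{prop connect} (b). Since $D(x)=D(x^*)$ and $D(o_0)=0$, it follows that $D=0$.
\end{proof}

We return to general $h$ and $\Gamma$. Let $\nu=\sum_{x\in Q}\PP(x\in\cA_0)>0$.

\begin{proposition}\label{prop hom}
There is a positive definite matrix $\Sigma_0$, depending only on $\PP$, with the following property. Let $f\in C_c^\infty(\R^d)$, and let $\bar u$ be the bounded solution of $\bar u-\frac12\nabla\cdot\Sigma_0\nabla\bar u=f$. Then, for every $K$,
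\[
\lim_{h\to0}L^{-d}\,\E\sum_{|[x]|\le KL}\chi(x)\,|u(x)-\bar u_L(x)|=0 .
\]
\end{proposition}

\begin{proof}
We may take $f$ real and nonzero, and it suffices to argue along subsequences.

{\it Step 1: weak limits.} For $y\in\R^d$ and $v=\lfloor Ly\rfloor$, put
\[
u^L(y,\omega)=\tilde u(\tau_{-v}\omega,o_v),\qquad D^L(y,\omega,x)=L\bigl(\tilde u(\tau_{-v}\omega,x+v)-\tilde u(\tau_{-v}\omega,o_v)\bigr).
\]
The functions $u^L$ are uniformly bounded. By \eqref{Lr} and \eqref{energy}, for each $x$ and each $r<2$ the functions $D^L(\cdot,\cdot,x)$ are bounded in $L^r(dy\times\PP)$, locally in $y$. Pass to a subsequence along which all of them have weak limits $\bar u$ and $D$. For $v'\in\Z^d$ we have
\begin{align*}
D^L(y,\omega,o_{v'})&=L\bigl(u^L(y+v'/L,\tau_{v'}\omega)-u^L(y,\omega)\bigr),\\
D^L(y,\omega,x+v')-D^L(y,\omega,o_{v'})&=D^L(y+v'/L,\tau_{v'}\omega,x).
\end{align*}
The first identity shows that $\bar u(y,\cdot)$ is shift invariant, hence deterministic. Taking expectations in it gives $\E D(y,\cdot,o_{e_i})=\partial_i\bar u(y)$. The second identity gives the cocycle relation for $D$.

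The sets $\Gamma$ and $\cA_h\setminus\cA_0$ have vanishing density. Fix $x$ and restrict $y$ to a bounded set. Outside a set of $(y,\omega)$ of vanishing measure, the map $*$ and the transitions of $P$ at $x+v$ are those for $h=0$ and $\Gamma=\emptyset$. There we have $D^L(x)=D^L(x^*)$ and, if $x\in\cA_0$, also $|(1-P_0)D^L(x)|\le CLh\to0$. These relations pass to the limit by uniform integrability. So for almost every $y$, the function $D(y,\cdot,\cdot)$ is a harmonic cocycle with slope $\nabla\bar u(y)$. Let $\mathsf j(y)$ be its flux.

{\it Step 2: the past is negligible.} For $\Phi\in C_c^\infty$ we claim that
\begin{equation}\label{past}
\E\,|\cB(\Phi_L,u-\tilde u)|=o(L^{d-2}).
\end{equation}
List $\Gamma$ as $y_1,\dots,y_k$ along the orbit, and put $\delta_i=(u-\tilde u)(y_i)$. On $\cM$, the function $u-\tilde u$ is supported in $\Gamma$. Hence
\[
\cB(\Phi_L,u-\tilde u)=\sum_{i\ge2}\delta_i\bigl(\Phi_L(y_i)-\Phi_L(y_{i-1})\bigr)+O(1).
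\]
This is always $O(L^2)$. Fix a small $\kappa>0$. Outside an event of probability $O(L^{-10})$, the jump lengths and the fields in \eqref{osc} are at most $L^\kappa$ throughout $B(0,L^3)$, and this ball contains $\Gamma$. By \eqref{eq u}, $|u(y_{i+1})-u(y_i)|\le Ch$. So \eqref{osc}, \eqref{energy} and the Cauchy--Schwarz inequality give
\[
\sum_i|\delta_{i+1}-\delta_i|\le C+L^{C\kappa}\bigl(k\,\cE(u)\bigr)^{1/2}\le CL^{d/2+C\kappa}.
\]
Cut $\Gamma$ into pieces of $\lceil L^{1/4}\rceil$ jumps, the last one possibly shorter, and replace $\delta_i$ by its first value on each piece. The error is $O(L^{d/2-3/4+C\kappa})$, which is $o(L^{d-2})$ because $d\ge3$. The sum now telescopes on each piece. By Theorem \ref{main} (b) and stationarity of the increments, its expected modulus is at most $CL^{7/4}L^{1/8}L^{-1}=CL^{7/8}$. This proves \eqref{past}.

{\it Step 3: the limiting equation.} By \eqref{eq u},
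\[
L^{2-d}\,\E\,\cB(\Phi_L,u)=L^{-d}\,\E\sum_x\chi\Phi_L(f_L-u)\to\nu\int\Phi\,(f-\bar u).
\]
On the left we replace $u$ by $\tilde u$, using \eqref{past}. We then apply Lemma \ref{lem div} and replace $\beta_v$ by $\beta^0_v$; the error vanishes by \eqref{Lr} and H\"older's inequality. Expanding as in \eqref{taylor}, the left side becomes
\[
\sum_i\int\partial_i\Phi(y)\,\E\beta_0^0\bigl([\cdot]_i,D^L(y)\bigr)\,dy+o(1).
\]
On the event $\Psi_0\le\rho$ we can pass to the weak limit. The complement contributes uniformly little for large $\rho$, again by \eqref{Lr}. We obtain
\begin{equation}\label{limit eq}
\nu\bar u-\nabla\cdot\mathsf j=\nu f
\end{equation}
in the sense of distributions.

The slopes of harmonic cocycles form a subspace of $\R^d$. By Lemma \ref{lem cocycle}, the flux is a linear function $\mathsf A$ on this subspace, and $\mathsf j=\mathsf A\nabla\bar u$. Suppose that some direction were orthogonal to all slopes. Then $\bar u$ and $\mathsf j$ would be invariant under translations in this direction. By \eqref{limit eq} so would $f$, which is impossible. So $\mathsf A$ is defined on $\R^d$. The matrix $\Sigma_0=(\mathsf A+\mathsf A^T)/\nu$ is positive definite by Lemma \ref{lem cocycle}, and \eqref{limit eq} is the equation in the statement. Its bounded solution is unique and is a Schwartz function.

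{\it Step 4: strong convergence.} By \eqref{energy},
\[
L^{2-d}\,\E\,\cE(u)+L^{-d}\,\E\sum_x\chi u^2\to\nu\int f\bar u=\int\nabla\bar u\cdot\mathsf A\nabla\bar u+\nu\int\bar u^2 .
\]
By weak lower semicontinuity and Lemma \ref{lem cocycle}, the lower limit of the first term is at least $\int\nabla\bar u\cdot\mathsf A\nabla\bar u$. So the upper limit of the second is at most $\nu\int\bar u^2$. Expanding the square and using weak convergence, we get
\[
\limsup L^{-d}\,\E\sum_{|[x]|\le KL}\chi\,(u-\bar u_L)^2\le\nu\int_{|y|>K}\bar u^2 .
\]
The left side increases with $K$ and the right side tends to zero. So the left side is zero for every $K$.
\end{proof}

\subsection{The value at the starting point}

Proposition \ref{prop hom} describes $u$ at typical points. We need it at $x_0$, where the frozen past ends.

\begin{proposition}\label{prop point}
Let $f\in C_c^\infty(\R^d)$ be complex valued with $\hat f\ge0$. Then $1_{x_0\in\cA_0}\bigl(u(x_0)-\bar u(0)\bigr)\to0$ in probability.
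\end{proposition}

\begin{proof}
We work on the event $x_0\in\cA_0$ and write $w=w(x_0,\cdot)$. We first show that
\begin{equation}\label{tested}
\sum_xw(x)\,|u(x)-\bar u_L(x)|\to0\quad\text{in probability.}
\end{equation}
By \eqref{key} and Theorem \ref{main} (b), the expected mass of $w$ outside $B(0,KL)$ is small for large $K$ and small $h$. Its expected mass on $\Gamma$ tends to zero, because an infinite orbit never returns to its past. In view of Proposition \ref{prop hom}, it remains to prove that $L^dw$ is uniformly integrable on $B(0,KL)\setminus\Gamma$.

We use Stampacchia's truncation \cite{Sta}. We have $w=\chi g$, where $g\ge0$ solves $(1-P^T+h\chi)g=h\delta_{x_0}$, and $\sum g\le2$. For $s>0$, the function $(1-P)(g\wedge s)$ is nonnegative wherever $g>s$. Hence
\[
\cE(g\wedge s)\le\langle(1-P)(g\wedge s),g\rangle\le hs .
\]
So $\varphi=\min(1,L^dg/t)$ satisfies $\cE(\varphi)\le L^{d-2}/t$ and $\sum\varphi^2\le2L^d/t$. Choose $r<2$ with $r^*>2$. Apply the Sobolev inequality in the box $|v|\le KL$ to the function $v\mapsto\max_{[x]=v}\tilde\varphi(x)$, and use Lemma \ref{lem ext}. Its normalized $\ell^{r^*}$ norm is at most $C_K\Xi\,t^{-1/2}$. Therefore
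\[
\#\{x\in B(0,KL)\setminus\Gamma:L^dw(x)>t\}\le(C_K\Xi)^{r^*}L^d\,t^{-r^*/2}.
\]
Since $r^*/2>1$, this proves \eqref{tested}.

For $\lambda>1$, let $w_\lambda$ be the endpoint law of the same chain $P$ from $x_0$, with stopping parameter $\lambda h$ in place of $h$. Then $w_\lambda\le\lambda w$. Equation \eqref{eq u} can be written as $(1-P)u=\lambda h\chi(f'-u)$ with $f'=u+(f_L-u)/\lambda$. So $u(x_0)=\sum w_\lambda f'$, and
\[
|u(x_0)|\le\|\bar u\|_\infty+\frac{2\|f\|_\infty}\lambda+\lambda\sum_xw\,|u-\bar u_L| .
\]
As $\hat f\ge0$, we have $\|\bar u\|_\infty=\bar u(0)$. Letting $h\to0$ and then $\lambda\to\infty$ gives
\begin{equation}\label{one side}
\bigl(|u(x_0)|-\bar u(0)\bigr)_+\to0\quad\text{in probability.}
\end{equation}

Finally we compute the mean. The functions
\[
y\mapsto\sum_{x\in Q}\E\bigl[1_{x\in\cA_0}f(y+[\pi^Tx]/L)\bigr]
\]
are uniformly Lipschitz. By stationarity, \eqref{key} and Proposition \ref{prop hom}, all used with $\Gamma=\emptyset$, they converge locally in $L^1$ to $\nu\bar u$. So they converge at $y=0$. Now use \eqref{key} with $Y=1$ and the given $N'$, for each $x_0\in Q$ with its own solution $u$. We get
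\[
\sum_{x_0\in Q}\E\bigl[1_{x_0\in\cA_0}\bigl(\bar u(0)-{\rm Re}\,u(x_0)\bigr)\bigr]\to0 .
\]
By \eqref{one side}, the negative parts of the integrands tend to zero. Hence ${\rm Re}\,u(x_0)\to\bar u(0)$ in probability. By \eqref{one side} again, the imaginary part tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (c)]
Put $\Sigma=4\ell^2\Sigma_0$. Fix $k\in\R^d$ and $s\ge0$. Let $Y_N$ be any function of $(X_i)_{-\lceil sN\rceil\le i\le0}$ with $|Y_N|\le1$, and set
\[
\varphi_N(t)=\overline\E\Bigl[1_{\Omega_\infty}Y_N\Bigl(e^{{\rm i}k\cdot X_{\lfloor Nt\rfloor}/\sqrt N}-e^{-t\,k\cdot\Sigma k/2}\Bigr)\Bigr].
\]
For $\lambda>0$ take $h=\lambda/N$, $N'=\lceil sN\rceil$ and
\[
f(y)=e^{2{\rm i}\ell k\cdot y/\sqrt\lambda}\,\zeta(y/K),
\]
where $\zeta\in C_c^\infty$ has $\hat\zeta\ge0$ and $\zeta(0)=1$. As $K\to\infty$, we have $\bar u(0)\to\lambda/(\lambda+k\cdot\Sigma k/2)$. Combine \eqref{key} with Proposition \ref{prop point} and average over $x_0\in Q$. Then let $K\to\infty$, which is allowed by Theorem \ref{main} (b). Since $T/N$ is asymptotically exponential with parameter $\lambda$, we obtain
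\[
\int_0^\infty e^{-\lambda t}\varphi_N(t)\,dt\to0\qquad\text{for every }\lambda>0 .
\]
The functions $\varphi_N$ are bounded. By Theorem \ref{main} (b) and stationarity of the increments, they are asymptotically equicontinuous. Every limit point is therefore continuous and has zero Laplace transform. So $\varphi_N(t)\to0$ for all $t$.

Thus an increment of the rescaled cycle is asymptotically Gaussian and independent of the preceding increments. By stationarity and induction on the number of increments, the finite dimensional distributions converge to those of Brownian motion with covariance $\Sigma$. Tightness follows from Theorem \ref{main} (b) with $q=4$ and Kolmogorov's criterion.
\end{proof}

\appendix
\section{Two multiscale lemmas}

Here an arbitrary set of points of $\Z^d$ is called bad, and $j$-bad points are defined through \eqref{defQ}. We refer to $b^j\Z^d$ as level $j$, with its nearest neighbour graph. The integer $b$ is large, depending only on $d$.

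Let $x$ be $j$-good, with $j\ge1$. If $\cQ(x)$ contains a $(j-1)$-bad point, choose one and remove from $\cQ(x)$ the cube of radius $12b^{j-1}$ around it. Otherwise remove nothing. The remaining set $A(x)$ is connected and consists of $(j-1)$-good points. If $x,x'$ are adjacent and $j$-good, then $|A(x)\cap A(x')|\ge b^d$.

For $\varphi:\Z^d\to\R$, let $\cD(\varphi)$ be the sum of $(\varphi(c)-\varphi(c'))^2$ over the pairs of adjacent good points.

\begin{lemma}\label{lem tree}
For $x\in\Z^d$ and $i\ge0$ there is a list of at most $C^{2^i}$ sets, each made of $2^i$ points at mutual distances larger than $6$, with the following property. Suppose that the bad set is finite and that $x$ is $j$-bad. Then for some $i\ge j$, some set $S$ in the list consists of bad points $c$ with good neighbours $c'$, such that for all finitely supported $\varphi$,
\begin{equation}\label{tree bound}
\sum_{c\in S}\varphi(c')\le C\sqrt{|S|\,\cD(\varphi)} .
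\end{equation}
The constant $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $\varphi_0=\varphi$. For $k$-good $y$, let $\varphi_k(y)$ be the average of $\varphi_{k-1}$ over $A(y)$. Let $\cD_k$ be the sum of the squared differences of $\varphi_k$ over adjacent $k$-good pairs.

The set $A(y)$ satisfies a Poincar\'e inequality with constant $C_db^2$. To see this, extend a function to the removed part by one of its values on the surrounding layer in $\cQ(y)$. This layer is connected and has bounded size, so the energy grows by a bounded factor. Then use the inequality for a cube. Comparing the averages over $A(y)$ and $A(y')$ through their intersection gives $\cD_k\le C_db^{2-d}\cD_{k-1}$. As $d\ge3$, we can fix $b$ so that
\begin{equation}\label{decay}
\cD_k\le8^{-k}\cD(\varphi).
\end{equation}
Also $\|\varphi_k\|_1\le(5/b)^d\|\varphi_{k-1}\|_1$, so $\varphi_k\to0$ uniformly.

A {\it node} of level $k$ is a pair $(y,y')$ of adjacent points, with $y$ $k$-bad and $y'$ $k$-good. We first find a root node. Let $x_k$ be a point of level $k$ nearest to $x$, so that $x_k\in\cQ(x_{k+1})$. Since the bad set is finite, high levels have no bad points. Let $i\ge j$ be maximal such that $\cQ(x_{i+1})$ contains an $i$-bad point. For $k>i$, all of $\cQ(x_{k+1})$ is $k$-good, and in particular $x_k$ is. Walk in $\cQ(x_{i+1})$ from $A(x_{i+1})$ to the first $i$-bad point $y$, and let $y'$ be the preceding point. This is the root. Comparing $\varphi_i(y')$ successively with $\varphi_{i+1}(x_{i+1}),\varphi_{i+2}(x_{i+2}),\dots$, we get
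\begin{equation}\label{root}
|\varphi_i(y')|\le C\sum_{k\ge i}\cD_k^{1/2}\le C8^{-i/2}\cD(\varphi)^{1/2}.
\end{equation}

Each node $(y,y')$ of level $k\ge1$ receives two children. Walk in $\cQ(y)$ from $A(y')\cap\cQ(y)$ to the first $(k-1)$-bad point $y_1$, with predecessor $y_1'$. Remove from $\cQ(y)$ the cube of radius $6b^{k-1}$ around $y_1$. What is left is connected and meets $A(y')$. It still contains a $(k-1)$-bad point, because $y$ is $k$-bad. A second walk in this set gives $(y_2,y_2')$. Both $y_1'$ and $y_2'$ are joined to $A(y')$ by good points. So for $m=1,2$, the square of $\varphi_{k-1}(y_m')-\varphi_k(y')$ is at most $C$ times the part of $\cD_{k-1}$ in $\cQ(y)\cup\cQ(y')$.

Let $S$ be the set of the bad points of the $2^i$ leaves. Each node has at most $(4b+1)^d$ possible bad points, which gives the size of the list. The descendants of a bad point of level $k$ lie within $\frac52b^k$ of it. Hence the nodes of a given level have distinct bad points, and the points of $S$ are more than $6$ apart. In particular, the cubes used at a given level have bounded overlap.

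There are $2^{i-k}$ nodes of level $k$, each with $2^k$ leaves. Summing along the tree and using the Cauchy--Schwarz inequality at each level,
\[
\sum_{c\in S}\varphi(c')\le2^i|\varphi_i(y')|+C\sum_{k<i}2^k\,2^{(i-k)/2}\,\cD_k^{1/2}.
\]
By \eqref{decay} and \eqref{root}, this is at most $C2^{i/2}\cD(\varphi)^{1/2}$.
\end{proof}

Say that a continuous curve in $\R^d$ {\it crosses at} a point $y$ of level $k$ if it has a piece that starts within distance $b^k$ of $y$ and ends when it first reaches distance $2b^k$.

\begin{lemma}\label{lem crossing}
Let $y$ be $j$-good. There is a nonempty connected set $\cK(y)$ of good points of $\Z^d$, within distance $3b^j$ of $y$, such that every curve that crosses at $y$ also crosses at some point of $\cK(y)$, taken at level $0$.
\end{lemma}

\begin{proof}
Put $\cK(y)=\{y\}$ for $j=0$, and $\cK(y)=\bigcup_{y'\in A(y)}\cK(y')$ for $j\ge1$. For adjacent good points of a positive level, the sets $A$ intersect, and so do the sets $\cK$. Since $A(y)$ is connected, $\cK(y)$ is connected by induction.

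Let $j\ge1$. A crossing at $y$ has points at distances $\frac54b^j$ and $\frac74b^j$ from $y$. Their nearest points of level $j-1$ lie in $\cQ(y)$ and are more than $24b^{j-1}$ apart. So one of them belongs to $A(y)$, and the curve crosses at it. The claim follows by induction.
\end{proof}

\end{document}
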